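\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\ep}{\varepsilon}
\newcommand{\OP}{O_{\mathbb P}(1)}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\title{Extreme values of the block determinants of a unitary Brownian motion and related characteristic polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We view the block determinants of a large unitary Brownian motion as a random field on the complex Grassmannian, and find its maximum over a general family of subspaces up to a tight error. This gives the Fyodorov--Hiary--Keating asymptotics, with the $\log\log n$ term and a tight remainder, for a block determinant over a time interval. We deduce the same asymptotics for the spherical ensemble and, in the bulk, for the characteristic polynomials of complex Ginibre matrices and of truncated unitary matrices.
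\end{abstract}

\tableofcontents

\section{Introduction}

The determinant of a square block of a Brownian motion on $\mathbf U(n)$ is well understood when $n$ is fixed. Baudoin and Wang \cite{BW} proved a Cauchy law for its windings and recovered Rouault's product formula \cite{Rou} for its modulus; see \cite{BDKW,BR} for later developments. They end their paper by pointing to the regime where the dimension and the size of the block grow proportionally. In this paper we show that the logarithm of the modulus then behaves like a branching random walk, precisely enough to locate its maximum. We write $\OP$ for a tight sequence of random variables.

\begin{theorem}\label{thm-block}
Let
\[
U_t=\begin{pmatrix}X_t&Y_t\\ Z_t&W_t\end{pmatrix},\qquad Z_t\in\C^{k\times k},
\]
be a Brownian motion on $\mathbf U(n)$ started from the Haar measure, with time normalized so that $\E(U_t\mid U_0)=e^{-t/2}U_0$. If $n\to\infty$ and $k/n\to\alpha\in(0,1)$, then
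\[
\max_{0\le t\le1}\log|\det Z_t|=\E\log|\det Z_0|+\frac1{\sqrt2}\Big(\log n-\frac34\log\log n\Big)+\OP .
\]
If $n=2k$, then moreover
\[
\sup_{0\le t\le 1,\ z\in\C}\log\frac{|\det(X_t-zZ_t)|}{(1+|z|^2)^{k/2}}=\E\log|\det Z_0|+\log n-\frac38\log\log n+\OP .
\]
\end{theorem}

In the second statement, the zeros in $z$ are the eigenvalues of the Grassmannian Brownian motion $X_tZ_t^{-1}$ of \cite{BW}. At a fixed time they form a Coulomb gas on the sphere. The method therefore reaches two-dimensional ensembles, and this is our main application.

\begin{theorem}\label{thm-char}
In each of the three cases below,
\[
\max_{z\in T}\big(\Psi(z)-\E\Psi(z)\big)=\frac1{\sqrt2}\Big(\log n-\frac34\log\log n\Big)+\OP .
\]
\begin{enumerate}
\item (Ginibre ensemble.) $\Psi(z)=\log|\det(G-z)|$, where $G$ is an $n\times n$ matrix of independent centered complex Gaussians of variance $1/n$, and $T=\{|z|\le r\}$ with $0<r<1$. Here $\E\Psi(z)=\frac n2(|z|^2-1)+O(1)$ on $T$.
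\item (Truncated unitary matrices.) $\Psi(z)=\log|\det(Z_0-z)|$, with $k/n\to\alpha\in(0,1)$, and $T=\{|z|\le r\}$ with $0<r<\sqrt\alpha$.
\item (Spherical ensemble.) $\Psi(z)=\sum_i\log|z-x_i|$, where $x_1,\dots,x_n\in\mathbb S^2$ have joint density proportional to $\prod_{i<j}|x_i-x_j|^2$, and $T=\mathbb S^2$.
\end{enumerate}
\end{theorem}

Expansions of this form were conjectured for Haar unitary matrices by Fyodorov, Hiary and Keating \cite{FHK}. On the circle, the first term was obtained in \cite{ABB}, the second in \cite{PZ1}, tightness in \cite{CMN} and the limit law in \cite{PZ2}. In the plane, the centered Ginibre field converges to a Gaussian free field \cite{RV}, and Lambert \cite{Lam} found the leading order of its maximum. The leading order is also known for Coulomb gases \cite{LLZ} and for matrices with independent entries \cite{CL}. For multiplicative chaos see \cite{BDHK}, and for dynamical fields see \cite{BF,BCH}. To our knowledge, neither the second term nor tightness was known for a two-dimensional ensemble. We do not prove convergence in law of the remainder, and in the first two cases we do not treat the edge of the spectrum.

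Both theorems follow from Theorem \ref{thm-main}, which concerns the determinant of a Gaussian matrix restricted to a varying $k$-dimensional subspace. The key step is to describe how two subspaces separate when both are cut by the same random hyperplanes. If their normalized distance is $d$ at the start and $\sqrt D$ once their dimension is down to $m$, then
\[
\frac{D}{1-D}\approx\frac km\cdot\frac{d^2}{1-d^2}.
\]
Moreover $1-D$ bounds the correlation between arbitrary functions of the next factors of the two determinants. The determinants thus nearly share their factors until $m\approx kd^2$ and are nearly independent afterwards. This replaces the Szeg\H o recursion used in \cite{CMN}. The barrier arguments built on it go back to Bramson \cite{Bra}; see also \cite{Rob}. The passage to eigenvalues rests on Krishnapur's matrix-valued Gaussian analytic functions \cite{Kri}.

Section 2 introduces the field and proves the two-point estimates. Section 3 determines its maximum over a family of subspaces. Section 4 contains the proofs of Theorems \ref{thm-block} and \ref{thm-char}.

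\medskip
\textbf{Notations:}
\begin{itemize}
\item $\psi=\Gamma'/\Gamma$, $\|\cdot\|_p$ is the $L^p$ norm and $\|\cdot\|_{HS}$ is the Hilbert--Schmidt norm.
\item A standard complex Gaussian variable has mean $0$ and $\E|\cdot|^2=1$.
\item The positive constants $c,C$ may change from line to line and never depend on the dimensions.
\end{itemize}

\section{Determinants as a random field on the Grassmannian}

\subsection{Gram--Schmidt decomposition}

Let $\mathcal H$ be $\C^N$ or $\ell^2$, and let $g_k,\dots,g_1$ be independent vectors with independent standard complex Gaussian coordinates. Only their projections on finite-dimensional subspaces are used. For a subspace $V\subset\mathcal H$ with orthonormal basis $e_1,\dots,e_k$, set
\[
\Phi(V)=\log\big|\det(\langle e_a,g_b\rangle)_{a,b\le k}\big|^2-\sum_{m=1}^k\psi(m).
\]
Put $V^{(k)}=V$ and $V^{(m-1)}=V^{(m)}\cap g_m^\perp$. Let $P_m$ be the orthogonal projection on $V^{(m)}$ and let $\gamma_m=|P_mg_m|^2$. Given $g_k,\dots,g_{m+1}$, the variable $\gamma_m$ has the gamma law of parameter $m$. The $\gamma_m$ are therefore independent, and the Gram--Schmidt process gives Bartlett's decomposition
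\begin{equation}\label{bartlett}
\Phi(V)=\sum_{m=1}^k\big(\log\gamma_m-\psi(m)\big).
\end{equation}
In particular $\E\Phi(V)=0$. Primes will refer to a second subspace $V'$ of dimension $k$. We use the distance
\[
d^2=d(V,V')^2=\frac1{2k}\|P_k-P_k'\|_{HS}^2=1-\frac1k\tr(P_kP_k'),
\]
and we write $b=-\log d^2\in[0,\infty]$.

\subsection{Distance process}

Let $K^{(m)}=\frac1m\tr(P_mP'_m)$ and $D^{(m)}=1-K^{(m)}$.

\begin{lemma}\label{one-step}
Condition on $g_k,\dots,g_{m+1}$ and write $K=K^{(m)}$, $D=D^{(m)}$.
\begin{enumerate}
\item For square integrable $f(\gamma_m)$ and $h(\gamma'_m)$,
\[
|\Cov(f(\gamma_m),h(\gamma_m'))|\le K\sqrt{\Var f(\gamma_m)\Var h(\gamma'_m)}.
\]
\item Let $p\ge2$ and let $m$ be large enough in terms of $p$. Then $D^{(m-1)}=D+DK\zeta_m$, where
\[
\|\zeta_m\|_p\le \frac{C_p}m,\qquad \Big|\E\zeta_m-\frac1m\Big|\le \frac{C_p}{m^{3/2}}.
\]
Moreover $\|\log\gamma_m-\log\gamma_m'\|_p\le C_p\sqrt{D/m}$.
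\end{enumerate}
\end{lemma}

\begin{proof}
We drop the index $m$. In bases of principal vectors, $\gamma$ and $\gamma'$ are the squared norms of two Gaussian vectors whose coordinates form independent pairs. The pairs have correlations $c_i\in[0,1]$ with $\sum c_i^2=mK$. The Laguerre polynomials $L_q$, which form an orthogonal basis for the law of $\gamma$, have generating function $(1-s)^{-m}e^{-s\gamma/(1-s)}$. As for Kibble's bivariate gamma law \cite{Kib}, a Gaussian integral gives
\[
\sum_{q,q'}s^qt^{q'}\,\E L_q(\gamma)L_{q'}(\gamma')=\prod_{i=1}^m(1-st\,c_i^2)^{-1}.
\]
Different degrees are thus uncorrelated. In degree $q\ge1$ the correlation is the average of $\prod c_i^{2a_i}$ over the multi-indices with $\sum a_i=q$. Since $\prod c_i^{2a_i}\le\frac1q\sum a_ic_i^2$, this average is at most $K$ by symmetry. This proves the first part.

For the second part, let $O(\ep)$ denote a variable whose norms of all the orders needed are at most $C_p\ep$. We use $g^*Bg=\tr B+O(\|B\|_{HS})$ and $(\gamma/m)^{\pm1}=1+O(m^{-1/2})$. With $u=Pg/|Pg|$ we have $P_{m-1}=P-uu^*$, so that
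\begin{equation}\label{increment}
(m-1)(K^{(m-1)}-K)=K-|P'u|^2-|Pu'|^2+|\langle u,u'\rangle|^2.
\end{equation}
The vector $u$ is uniform on the unit sphere of $V^{(m)}$. Hence $|P'u|^2$ has mean $K$ and is $O(K)$, while $1-|P'u|^2$ has mean $D$ and is $O(D)$. The same holds for $|Pu'|^2$. From $\langle Pg,P'g\rangle=mK+O(\sqrt{mK})$ we get
\[
|\langle u,u'\rangle|^2=K^2+O(Km^{-1/2}).
\]
So \eqref{increment} is $O(K)$ and has mean $-DK+O(Km^{-1/2})$.

Next, let $h=(P-P')g$. Then $\E|h|^2=2mD$, $|h|^2=O(mD)$ and $\langle Pg,h\rangle=mD+O(\sqrt{mD})$. The pairs $(Pg,P'g)$ and $(Pg,h)$ have the same Gram determinant, and therefore
\[
1-|\langle u,u'\rangle|^2=\frac{\gamma|h|^2-|\langle Pg,h\rangle|^2}{\gamma\gamma'}=\frac{|h|^2}m-D^2+O(Dm^{-1/2}).
\]
The right side of \eqref{increment} also equals
\[
-D+(1-|P'u|^2)+(1-|Pu'|^2)-(1-|\langle u,u'\rangle|^2).
\]
It is thus $O(D)$ and has mean $-DK+O(Dm^{-1/2})$. As $\min(D,K)\le2DK$, the bounds on $\zeta_m$ follow. If $DK=0$ the distance does not change, and we set $\zeta_m=1/m$.

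Finally $|\log\gamma-\log\gamma'|\le|\gamma-\gamma'|(1/\gamma+1/\gamma')$, and $\gamma-\gamma'=g^*(P-P')g=O(\sqrt{mD})$.
\end{proof}

\subsection{Decomposition into scales}

Let $m_*$ be a large constant and assume $k\ge e\,m_*$. Put
\[
L=\lfloor\log(k/m_*)\rfloor,\qquad m_j=\lfloor ke^{-j}\rfloor,\qquad \F_j=\sigma(g_m:m>m_j),\qquad 0\le j\le L.
\]
Note that $m_j\ge e^{L-j}$. The $j$-th \emph{scale} is the set of indices $m_j<m\le m_{j-1}$. Define
\[
\xi_j=\sum_{m_j<m\le m_{j-1}}(\log\gamma_m-\psi(m)),\qquad S_j=\xi_1+\dots+\xi_j.
\]
The variable $\xi_j$ is independent of $\F_{j-1}$. Its density is log-concave, because that of $\log\gamma_m$ is. By Stirling's formula, $\Var\xi_j=1+O(1/m_j)$ and $\log\E e^{\lambda\xi_j}=\lambda^2/2+O(1/m_j)$ for each fixed $\lambda\ge0$.

Write $K_j=K^{(m_j)}$, $D_j=D^{(m_j)}$ and $R_j=\log(D_j/K_j)$. Consider the events
\[
\mathcal B_j=\{|R_j-R_{j-1}-1|>m_j^{-1/5}\},\qquad \G_j=\mathcal B_1^c\cap\dots\cap\mathcal B_j^c.
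\]
If $R_{j-1}$ is infinite, then $R_j=R_{j-1}$ and we agree that $\mathcal B_j$ does not occur. On $\G_j$ we have $R_j=R_0+j+O(1)$, and hence
\begin{equation}\label{good}
K_j\le Ce^{b-j},\qquad c\min(1,e^{j-b})\le D_j\le Ce^{j-b}.
\end{equation}

\begin{lemma}\label{scale}
Let $p\ge2$, and let $m_*$ be large enough in terms of $p$. Conditionally on $\F_{j-1}$ the following hold, with constants $C_p$ that do not depend on $m_*$.
\begin{enumerate}
\item $K_j\le3K_{j-1}$. If $f$ is a function of the $\gamma_m$ of scale $j$, and $f'$ a function of the $\gamma'_m$ of scale $j$, then $|\Cov(f,f')|\le3K_{j-1}\sqrt{\Var f\Var f'}$.
\item $\E D_j^p\le C_pD_{j-1}^p$ and $\E|\xi_j-\xi_j'|^p\le C_pD_{j-1}^{p/2}$.
\item $\Pp(\mathcal B_j)\le C_pm_j^{-p}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The projections decrease as $m$ decreases, and so does $\tr(P_mP_m')$. Thus $K^{(m)}\le3K_{j-1}$ for $m_j\le m\le m_{j-1}$. Expand $f$ and $f'$ in martingale differences. Given the past, the differences at step $m$ are functions of $\gamma_m$ and of $\gamma_m'$ respectively. Lemma \ref{one-step} and the Cauchy--Schwarz inequality give (1).

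Since $D^{(m-1)}=D^{(m)}(1+K^{(m)}\zeta_m)$, each step multiplies $\|D^{(m)}\|_p$ by at most $1+C_p/m$. The variables $\log\gamma_m-\log\gamma'_m$ are martingale differences, so Burkholder's inequality completes the proof of (2).

At step $m$, the quantity $\log(D/K)$ increases by
\[
\log(1+K\zeta_m)-\log(1-D\zeta_m)=\zeta_m+O(\zeta_m^2),
\]
provided $|\zeta_m|\le1/2$. Apply Lemma \ref{one-step} with the exponent $4p+4$, together with Markov's and Burkholder's inequalities. Outside an event of probability $C_pm_j^{-p}$, all the $|\zeta_m|$ of the scale are at most $m_j^{-3/4}$, and their sum is within $m_j^{-1/4}$ of the sum of their conditional means. The latter sum is $1+O(m_j^{-1/2})$, which proves (3).
\end{proof}

The next lemma allows us to ignore the events $\mathcal B_j$, even when we estimate very small expectations.

\begin{lemma}\label{failure}
Let $\Lambda\ge1$, and let $m_*$ be large enough in terms of $\Lambda$. Suppose that a nonnegative adapted process $(\Xi_j)_{0\le j\le L}$ and numbers $z_j$ satisfy
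\[
\E(\Xi_j^2\mid\F_{j-1})\le\Lambda^2\Xi_{j-1}^2,\qquad \E(\Xi_j;\G_j)\le z_j,\qquad z_{j-1}\le\Lambda z_j.
\]
Then $\E\,\Xi_j\le C_\Lambda z_j$.
\end{lemma}

\begin{proof}
For $h<j$, the conditional Cauchy--Schwarz inequality gives
\[
\E(\Xi_j;\G_h\cap\mathcal B_{h+1})\le C_p\,m_{h+1}^{-p/2}\Lambda^{j-h}z_h\le C_p(\Lambda^2e^{-p/2})^{j-h}z_j.
\]
Choose $p$ with $e^{p/2}\ge2\Lambda^2$ and sum over $h$.
\end{proof}

Taking $\Xi_j=K_j$ and $\Xi_j=D_j^{p/2}$, we obtain for $m_*$ large
\begin{equation}\label{moments}
\E K_j\le C\min(1,e^{b-j}),\qquad \E D_j^{p/2}\le C_p(e^jd^2)^{p/2}.
\end{equation}

\subsection{A ballot estimate}

Estimates of the following kind are classical. We include a proof, in the spirit of \cite{DSW}, because our increments are not identically distributed.

\begin{lemma}\label{ballot}
Let $\eta_1,\dots,\eta_t$ be independent centered log-concave variables with variances in $[\frac12,2]$, and let $\Sigma_j$ be their partial sums. Let $f_0=0$ and $|f_j-f_h|\le c_0|j-h|^{1/4}$. For $y,y'\ge0$, the walk $y_j=y+f_j+\Sigma_j$ satisfies
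\[
\Pp\big(y_j\ge0\text{ for all }j\le t,\ y_t\in[y',y'+1]\big)\le C\,\frac{(1+y)(1+y')}{(1+t)^{3/2}},
\]
where $C$ depends only on $c_0$.
\end{lemma}

\begin{proof}
By log-concavity the $\eta_j$ have uniform exponential tails, $\E\Sigma_s^+\ge c\sqrt s$, and a sum of $s$ of them has a density bounded by $C/\sqrt s$. Let $\tau=\min\{j:y+c_0j^{1/4}+\Sigma_j<0\}$. By Harris' inequality,
\[
c\sqrt s\,\Pp(\tau>s)\le\E(\Sigma_s^+;\tau>s)\le\E(\Sigma_s+y+c_0s^{1/4};\tau>s).
\]
Optional stopping gives $\E(\Sigma_s;\tau>s)=\E(-\Sigma_\tau;\tau\le s)$, and
\[
-\Sigma_\tau\le y+(c_0+1)\tau^{1/4}+\sum_j(|\eta_j|-j^{1/4})^+.
\]
The last sum has bounded mean. With $q=\max_{s\le t}\sqrt s\,\Pp(\tau>s)$ we get, for every $s_0\ge1$,
\[
q\le C\big(1+y+\E(\tau\wedge t)^{1/4}\big)\le C\big(1+y+s_0^{1/4}+s_0^{-1/4}q\big).
\]
Taking $s_0$ large yields $q\le C(1+y)$.

Apply this to the first third of the increments, and to the last third with order and signs reversed. Given both, the middle third must fall in a prescribed interval of length one, which has probability at most $C/\sqrt t$.
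\end{proof}

\section{Maximum over a family of subspaces}

\subsection{Main theorem}

Let $(T,\varrho)$ be a compact metric space with a probability measure $\mu$. Let $(V_x)_{x\in T}$ be a possibly random family of $k$-dimensional subspaces, independent of the $g_m$. We assume that the projection on $V_x$ and the projections of the $g_m$ on $V_x$ are continuous in $x$. We write $\Phi(x)=\Phi(V_x)$ and $d(x,x')=d(V_x,V_{x'})$, and consider three conditions.
\begin{itemize}
\item[(H1)] For $0<\ep\le1$, the space $T$ is covered by at most $C_0\ep^{-Q}$ balls of radius $\ep$.
\item[(H2)] $\E\, d(x,x')^p\le C_0\,\varrho(x,x')^p$ for all $x,x'$.
\item[(H3)] $\iint\Pp(d(x,x')\le\ep)\,d\mu(x)\,d\mu(x')\le C_0\ep^Q$ for $k^{-1/2}\le\ep\le1$.
\end{itemize}

\begin{theorem}\label{thm-main}
For every $Q>0$ there is $p=p(Q)>2$ with the following property. Assume (H1)--(H3), and put
\[
\beta=\sqrt Q,\qquad \mathfrak m_k=\beta\log k-\frac3{2\beta}\log\log k.
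\]
Then, for all large $k$ and all $a\ge0$,
\[
\Pp\big(\max_T\Phi>\mathfrak m_k+a\big)\le C(1+a)e^{-\beta a}.
\]
Moreover, for every $\delta>0$ there is $a$ such that $\Pp(\max_T\Phi<\mathfrak m_k-a)\le\delta$ for all large $k$. The constants and thresholds depend only on $Q$, $C_0$ and $\delta$.
\end{theorem}

We argue conditionally on the family $(V_x)$ and average over it at the end. The constant $m_*$ is chosen last. It only has to meet finitely many requirements from Section 2, all determined by $Q$. We first record a bound on averages that will be used in Section 4.

\begin{lemma}\label{average}
Under (H3), $\E|\int f\Phi\,d\mu|^2\le C\sup|f|^2$ for every bounded measurable function $f$.
\end{lemma}

\begin{proof}
By Lemma \ref{scale}(1) and \eqref{moments},
\[
|\Cov(\Phi(x),\Phi(x'))|\le C+C\sum_{j<L}\E K_j\le C+C\min(b,L).
\]
By (H3), the right side has bounded mean under $\Pp\otimes\mu\otimes\mu$.
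\end{proof}

\subsection{Upper bound}

\emph{Step 1: the barrier.} We replace the last $m_L$ terms of \eqref{bartlett} by
\[
\xi_{L+1}=m_L\log\Big(1+\sum_{m\le m_L}|P_{m_L}g_m|^2\Big),
\]
so that $\Phi\le S_{L+1}+C$. This variable is independent of $\F_L$ and has all exponential moments. Since $s\mapsto\log(1+s^2)$ is Lipschitz, it also satisfies $\E(|\xi_{L+1}-\xi_{L+1}'|^p\mid\F_L)\le CD_L^{p/2}$. The constants here depend on $m_*$, but they enter each estimate only once.

For $0\le j\le L$ let
\[
B_j=a+\beta j-\frac3{2\beta}\log(1+j)+\frac2\beta\log\big(1+\min(j,L-j)\big),
\]
and let $B_{L+1}=B_L$. Thus $B_{L+1}=\mathfrak m_k+a+O(1)$. For a point $x$, let $y_j=B_j-S_j(x)$ and let $A_j$ be the indicator of $\{y_h\ge0\text{ for all }h\le j\}$, with $A_{-1}=1$. Put
\[
\lambda=\beta+1,\qquad M_j=A_{j-1}e^{-\lambda y_j},\qquad w_j=\frac{(1+a)\,e^{-\beta a-\beta^2j/2}}{(1+\min(j,L+1-j))^{2}}.
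\]

Tilt the measure by $e^{\beta S_j}$. The $\gamma_m$ involved become gamma variables of parameter $m+\beta$. The $\xi_h$ remain independent and log-concave, with mean $\beta+O(1/m_h)$ and variance $1+O(1/m_h)$. Lemma \ref{ballot} applies to $(y_h)$ under this measure. Undoing the tilt, we get for $j\le L$
\[
\Pp(A_j=1,\ y_j\in[y',y'+1])\le Cw_j(1+y')e^{\beta y'}.
\]
Hence $\E A_je^{-\lambda y_j}\le Cw_j$. Since $M_j\le A_{j-1}e^{-\lambda y_{j-1}}e^{\lambda\xi_j+C}\le M_{j-1}e^{\lambda\xi_j+C}$, it follows that
\begin{equation}\label{weight}
\E M_j\le Cw_j,\qquad 0\le j\le L+1.
\end{equation}

\emph{Step 2: increments near the barrier.} We claim that if $p$ is large in terms of $Q$, then for $i\le L+1$
\begin{equation}\label{weighted-increment}
\E\big(M_i(x)\,|S_i(x)-S_i(x')|^p\big)\le Cw_i\,\big(e^id(x,x')^2\big)^{p/2}.
\end{equation}
By Lemma \ref{scale}(2), \eqref{good} and \eqref{weight}, Lemma \ref{failure} applies to $\Xi_j=M_jD_j^{p/2}$ and gives
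\[
\E M_jD_j^{p/2}\le Cw_j(e^jd^2)^{p/2},\qquad j\le L.
\]
For $1\le j\le i$, we integrate out the scales after $j$ and then use the Cauchy--Schwarz inequality on scale $j$. This gives
\[
\E M_i|\xi_j-\xi_j'|^p\le C\Lambda_0^{i-j}\,\E M_{j-1}D_{j-1}^{p/2}\le C\Lambda_1^{i-j}w_i(e^jd^2)^{p/2},
\]
where $\Lambda_0$ and $\Lambda_1$ depend only on $Q$. By H\"older's inequality,
\[
|S_i-S_i'|^p\le C\sum_{j\le i}e^{(i-j)p/4}|\xi_j-\xi_j'|^p.
\]
The claim follows as soon as $e^{p/4}>\Lambda_1$. We fix such a $p$, with in addition $p>2Q+2$.

\emph{Step 3: chaining.} Choose increasing $e^{-h/2}$-nets $T_h$ of $T$ with $|T_h|\le Ce^{Qh/2}$. For $x\in T_h$, let $\bar x$ be a nearest point of $T_{h-1}$. By continuity it suffices to bound the probability that $S_i(x)>B_i$ for some $i\le L+1$ and some $x\in\bigcup T_h$.

On this event take the least such $i$, so that $A_{i-1}=1$ at every point of every net. Take $H\ge i$ and $x_H\in T_H$ with $S_i(x_H)>B_i$, and define $x_{h-1}=\bar x_h$ recursively. Let $h\ge i$ be the least index with $S_i(x_h)>B_i-e^{-(h-i)/4}$. Then $M_i(x_h)\ge e^{-\lambda}$. If $h>i$, we also have
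\[
S_i(x_h)-S_i(\bar x_h)\ge ce^{-(h-i)/4}.
\]
By Markov's inequality, \eqref{weight}, \eqref{weighted-increment} and (H2), the probability is at most
\[
C\sum_{i\le L+1}\sum_{h\ge i}e^{Qh/2}\,w_i\,e^{-p(h-i)/4}\le C\sum_{i\le L+1}e^{Qi/2}w_i\le C(1+a)e^{-\beta a}.
\]
This proves the upper bound.

\subsection{Lower bound}

\emph{Step 1: a Gaussian walk.} The variable $\log\gamma_m$ has variance $\psi'(m)$ and entropy $\log\Gamma(m)-m\psi(m)+m$. By Stirling's formula, its standardization has relative entropy $O(1/m)$ with respect to the standard normal law. Talagrand's inequality \cite{Tal} bounds the squared quadratic Wasserstein distance to that law by twice the relative entropy. Since the monotone coupling is optimal, there is a standard normal variable $\nu_m$, which is a function of $\gamma_m$, such that
\[
\|\log\gamma_m-\psi(m)-\sqrt{\psi'(m)}\,\nu_m\|_2\le C/m.
\]
Let $N_j$ be the sum of the $\sqrt{\psi'(m)}\,\nu_m$ over scale $j$, normalized to have variance one. At each point $x$, the $N_j$ are independent standard normal variables, and
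\begin{equation}\label{gaussian}
\|\xi_j-N_j\|_2\le Cm_j^{-1/2}.
\end{equation}

Fix an integer $r$. Until Step 4, constants do not depend on $r$. Put
\[
\ell=L-r,\qquad v=\beta-\frac{3\log\ell}{2\beta\ell},\qquad \ep=\min\Big(\frac12,\frac\beta4\Big),\qquad\lambda=v-\ep,
\]
and take $k$ so large that $v\ge3\beta/4$. Then $2\lambda\ge v+\ep$. In this subsection $y_j=1$ for $j\le r$, and
\[
y_j=1+v(j-r)-\sum_{r<h\le j}N_h,\qquad r\le j\le L.
\]
As before, $A_j$ is the indicator that $y_h\ge0$ for all $h\le j$. Define
\[
I(x)=A_L\mathbf 1_{\{y_L\le2\}},\qquad H_j=\E(I\mid\F_j),\qquad \pi=\E I,
\]
\[
\theta_j=\frac{e^{-v^2(L-j)/2}}{(L-j+1)^{3/2}},\qquad u_j=\frac{e^{-v^2(j-r)/2}}{(j-r+1)^{3/2}}\qquad(r\le j\le L),
\]
and put $u_j=1$ for $j<r$.

Over $t$ steps from $y$ to $y'$, the law of the walk $(y_j)$ has density $e^{v(y'-y)-v^2t/2}$ with respect to the centered Gaussian walk. Hence
\begin{equation}\label{one-point}
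H_j\le C\theta_jA_je^{-\lambda y_j},\qquad \E A_je^{-(v+\ep)y_j}\le Cu_j,\qquad \pi\ge c\,\theta_r.
\end{equation}
The first two bounds follow from Lemma \ref{ballot}. For the third, embed the centered walk in a Brownian motion and use the reflection principle.

\emph{Step 2: covariances.} Fix two points $x,x'$ and let $\Xi_j=K_jA_jA_j'e^{-\lambda(y_j+y_j')}$. Given $\F_{j-1}$, the variable $H_j$ is a function of the $\gamma_m$ of scale $j$. Lemma \ref{scale}(1) and \eqref{one-point} therefore give
\begin{equation}\label{cov}
\Cov(I,I')=\sum_{j=r+1}^L\E\Cov(H_j,H_j'\mid\F_{j-1})\le C\sum_{j=r}^{L-1}\theta_j^2\,\E\,\Xi_j.
\end{equation}
Let $q=\max(r,\lceil b\rceil)$. For $j\le q$, the Cauchy--Schwarz inequality and \eqref{one-point} give
\[
\E A_jA_j'e^{-\lambda(y_j+y_j')}\le Cu_j.
\]
For $j>q$, Lemma \ref{scale}(1) gives
\[
\E\big(e^{\lambda(N_j-v)+\lambda(N_j'-v)}\mid\F_{j-1}\big)\le e^{\ep^2-v^2}(1+CK_{j-1}).
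\]
On the good events, the product of the factors $1+CK_{j-1}$ over $j>q$ is bounded, by \eqref{good}. Iterating, we obtain $\E(\Xi_j;\G_j)\le z_j$ with
\[
z_j=C\min(1,e^{b-j})\,u_{j\wedge q}\,e^{(\ep^2-v^2)(j-q)^+}.
\]
Since $K_j\le3K_{j-1}$, Lemma \ref{failure} applies with $\Lambda$ depending only on $Q$. Thus $\E\,\Xi_j\le Cz_j$.

For $j\ge q$ we have $\theta_j^2e^{-v^2(j-q)}\le\theta_q^2(1+j-q)^3$. As $\ep^2<1$, the terms of \eqref{cov} with $j\ge q$ add up to at most $C\theta_q^2u_qe^{b-q}$. Therefore
\begin{equation}\label{cov2}
\Cov(I,I')\le C\theta_r^2\min(1,e^{b-r})+C\sum_{j=r}^L\theta_j^2u_j\mathbf 1_{\{b\ge j-1\}}.
\end{equation}

\emph{Step 3: the variance.} By (H3), the event $\{b\ge j-1\}$ has measure at most $Ce^{-\beta^2j/2}$ under $\Pp\otimes\mu\otimes\mu$. Write $t=j-r$ and $s=L-j$. By the choice of $v$, and because $\ell^{s/\ell}\le1+s$,
\[
e^{(v^2-\beta^2)t/2}\le C\ell^{-3t/(2\ell)}\le C\Big(\frac{1+s}{\ell}\Big)^{3/2}.
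\]
It follows that
\[
\frac{\theta_j^2u_je^{-\beta^2j/2}}{\theta_r^2}\le Ce^{-\beta^2r/2}\Big(\frac{\ell+1}{(1+s)(1+t)}\Big)^{3/2}.
\]
The sum of the last factor over $s+t=\ell$ is bounded. For the first term of \eqref{cov2}, we distinguish $b\le r/2$ from $b>r/2$. The variable $J=\int I\,d\mu$ has mean $\pi$ given the family, so we obtain
\begin{equation}\label{variance}
\Var J\le C\big(e^{-r/2}+e^{-Qr/4}\big)\pi^2.
\end{equation}

\emph{Step 4: conclusion.} Let $\Delta=\Phi-\sum_{r<j\le L}N_j$. We claim that $\E I|\Delta|\le C_r\pi$. The first $r$ scales and the last $m_L$ terms of \eqref{bartlett} are independent of $I$, and their sum has $L^2$ norm at most $C_r$. For $r<j\le L$ we use $I\le A_{j-1}e^{(v+\ep)(2-y_L)}$. By \eqref{gaussian} and \eqref{one-point},
\[
\E I|\xi_j-N_j|\le Cu_j\,m_j^{-1/2}e^{(\ep^2-v^2)(L-j)/2}\le C\pi(L-j+1)^{3/2}e^{(\ep^2-1)(L-j)/2}.
\]
These bounds are summable, which proves the claim.

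Given $\delta$, choose $r$ so that $\Pp(J\le\pi/2)\le\delta/2$, using \eqref{variance}. Then choose $a'$ so that
\[
\Pp\Big(\int I\mathbf 1_{\{\Delta<-a'\}}\,d\mu\ge\frac\pi2\Big)\le\frac{2C_r}{a'}\le\frac\delta2.
\]
With probability at least $1-\delta$, some point has $I=1$ and $\Delta\ge-a'$. At this point
\[
\Phi\ge v\ell-1-a'\ge\mathfrak m_k-C_r-a'.
\]
The proof of Theorem \ref{thm-main} is complete. \qed

\section{Limit theorems}

\subsection{Block determinants}

\begin{proof}[Proof of Theorem \ref{thm-block}]
The law of a unitary Brownian motion started at the identity is invariant under conjugation and inversion. We may therefore write $U_t=\Omega_t^*U_0$, where $\Omega$ is such a motion, independent of $U_0$. We realize the first $k$ columns of $U_0$ as $\Gamma(\Gamma^*\Gamma)^{-1/2}$, where $\Gamma$ has columns $g_1,\dots,g_k\in\C^n$. For every isometry $B:\C^k\to\C^n$,
\[
\log\Big|\det B^*\binom{X_t}{Z_t}\Big|^2=\Phi(\Omega_tB\C^k)+\sum_{m=1}^k\psi(m)-\log\det\Gamma^*\Gamma.
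\]
The last term depends on neither $t$ nor $B$. Its variance is $\sum_{n-k<m\le n}\psi'(m)$, which is bounded because $\alpha<1$.

For the first statement we take $B=\binom0{I_k}$ and $T=[0,1]$, with $\varrho=|t-s|^{1/2}$ and $Q=2$. For the second we take $B_z=(1+|z|^2)^{-1/2}\binom{I_k}{-\bar zI_k}$ and $T=[0,1]\times\mathbb S^2$, with $\varrho$ equal to $|t-s|^{1/2}$ plus the chordal distance, and $Q=4$. In both cases $\mu$ is the uniform measure and (H1) holds.

To check (H2) and (H3), let $P,P'$ be projections of rank $k$ and put
\[
\mathcal D_\tau=1-\frac1k\tr(P\Omega_\tau P'\Omega_\tau^*).
\]
By stationarity of the increments, the squared distance between two members of our family has the law of some $\mathcal D_\tau$. Here $\tau=|t-s|$, and $\mathcal D_0+\tau$ is comparable to $\varrho^2$. It\^o's formula gives
\[
d\mathcal D=\Big(1-\frac kn-\mathcal D\Big)d\tau+d\mathcal M,\qquad
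\frac{d\langle\mathcal M\rangle}{d\tau}=\frac{\|[P',\Omega^*P\Omega]\|_{HS}^2}{nk^2}\le\frac{8\mathcal D}{nk}.
\]
For integers $q\ge1$ we get $\frac d{d\tau}\E\mathcal D^q\le C_q\E\mathcal D^{q-1}$. By induction $\E\mathcal D_\tau^q\le C_q(\mathcal D_0+\tau)^q$, which yields (H2). For $\tau\le1$, the same equation gives
\[
\E\mathcal D_\tau\ge c(\mathcal D_0+\tau),\qquad \Var\mathcal D_\tau\le Ck^{-2}(\mathcal D_0+\tau)^2.
\]
Thus $\Pp(d\le c\varrho)\le Ck^{-2}$, and (H3) follows since $Q\le4$. It remains to apply Theorem \ref{thm-main} and divide by two.
\end{proof}

\subsection{The spherical ensemble}

We use two theorems of Krishnapur \cite{Kri}. Let $G_0,G_1,\dots$ be independent $l\times l$ matrices of independent standard complex Gaussians. The zeros of $\det(G_0+zG_1)$ form a determinantal process with kernel
\begin{equation}\label{sphere}
(1+z\bar w)^{l-1}\quad\text{with respect to}\quad\frac l\pi(1+|z|^2)^{-l-1}\,d^2z,
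\end{equation}
which is the stereographic image of the spherical ensemble with $l$ points. The zeros of $\det\sum_{j\ge0}z^jG_j$ in the unit disc form a determinantal process with kernel
\begin{equation}\label{hyperbolic}
(1-z\bar w)^{-l-1}\quad\text{with respect to}\quad\frac l\pi(1-|z|^2)^{l-1}\,d^2z.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm-char}(3)]
Take $l=n$ and $V_z=\C^n\otimes(1,z)$. Then $d$ is half the Euclidean distance on $\mathbb S^2$, so (H1)--(H3) hold with $Q=2$. Up to an additive constant,
\[
\Phi(z)=\log|\det(G_0+zG_1)|^2-n\log(1+|z|^2).
\]
Hence $\Phi-2\Psi$ does not depend on $z$. By rotation invariance, $\int\Psi\,d\mu$ is deterministic and equals $\E\Psi(z)$. Thus $2(\Psi-\E\Psi)=\Phi-\int\Phi\,d\mu$, and we conclude by Theorem \ref{thm-main} and Lemma \ref{average}.
\end{proof}

\subsection{Localization}

Let $M$ be $G$ or $Z_0$, and let $s$ be its size. Its eigenvalues form a determinantal process $\mathcal Z$ with kernel $\sum_{j<s}\varphi_j(z)\overline{\varphi_j(w)}$; see \cite{HKPV,ZS}. Here $\varphi_j$ is the $L^2$ normalization of $z^je^{-n|z|^2/2}$ in the first case. In the second case it is that of $z^j(1-|z|^2)^{(l-1)/2}$ on the unit disc, with $l=n-k$. Let $\mathcal Z_\infty$ be the process obtained by summing over all $j\ge0$. It is the infinite Ginibre process of intensity $n/\pi$ in the first case, and the process \eqref{hyperbolic} in the second.

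Fix $r'>r$, with $r'<1$ in the first case and $r'<\sqrt\alpha$ in the second. Let $\chi$ be a smooth radial probability density supported in $\{|z|<r'-r\}$. The function $\phi=\log|\cdot|^2-\chi*\log|\cdot|^2$ vanishes outside that disc. For a configuration $\mathcal Z$ define
\[
\mathcal L_{\mathcal Z}(z)=\sum_{w\in\mathcal Z}\phi(z-w).
\]
On $T$ this depends only on the points in $\{|z|\le r'\}$. If $F$ is holomorphic with zeros $\mathcal Z$, the mean value property gives
\begin{equation}\label{jensen}
\mathcal L_{\mathcal Z}=\log|F|^2-\chi*\log|F|^2\qquad\text{on }T.
\end{equation}

\begin{lemma}\label{local}
To prove parts (1) and (2) of Theorem \ref{thm-char}, it is enough to show that
\begin{equation}\label{goal}
\max_T\big(\mathcal L_{\mathcal Z_\infty}-\E\mathcal L_{\mathcal Z_\infty}\big)=\sqrt2\log n-\frac3{2\sqrt2}\log\log n+\OP.
\end{equation}
\end{lemma}

\begin{proof}
For a determinantal process with projection kernel $\mathcal K$, the variance of $\sum_{w\in\mathcal Z}f(w)$ is $\frac12\iint|f(z)-f(w)|^2|\mathcal K(z,w)|^2$. Comparing with $f(z)=z$, we bound it by
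\[
\mathrm{Lip}(f)^2\,\E|\tr M|^2\le\mathrm{Lip}(f)^2.
\]
The function $\chi*\Psi$ and its derivatives are linear statistics of Lipschitz functions. The Sobolev embedding $H^2\subset C^0$ then gives $\sup_T|\chi*(\Psi-\E\Psi)|=\OP$. By \eqref{jensen}, we may thus replace $2(\Psi-\E\Psi)$ by $\mathcal L_{\mathcal Z}-\E\mathcal L_{\mathcal Z}$.

The intensities of $\mathcal Z_\infty$ and $\mathcal Z$ differ by $\sum_{j\ge s}|\varphi_j(z)|^2$. In the first case, this is $n/\pi$ times the probability that a Poisson variable of mean $n|z|^2$ is at least $n$. In the second, it is $\frac l\pi(1-|z|^2)^{-2}$ times the probability that a negative binomial variable of mean $(l+1)|z|^2/(1-|z|^2)$ is at least $k$. By Chernoff's bound both are $O(e^{-cn})$, uniformly on $\{|z|\le r'\}$. So $\E\mathcal L_{\mathcal Z}-\E\mathcal L_{\mathcal Z_\infty}\to0$ uniformly on $T$.

The $\varphi_j$ remain orthogonal on $\{|z|\le r'\}$. By \cite[Theorem 4.5.3]{HKPV}, the restriction of either process to this disc is a mixture of projection processes, in which each of its $\varphi_j$ is retained independently with probability $\int_{|z|\le r'}|\varphi_j|^2$. The two restrictions can therefore be coupled to agree with probability $1-O(e^{-cn})$.

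Finally, consider the mean in the Ginibre case. It is radial, and its Laplacian is $2n+O(e^{-cn})$ on $T$. By \eqref{bartlett} it equals $-n/2+O(1)$ at the origin. This gives the stated formula for $\E\Psi$.
\end{proof}

\subsection{Truncated unitary matrices and the Ginibre ensemble}

\begin{proof}[Proof of Theorem \ref{thm-char}(2)]
Take $V_z=\C^l\otimes(1,z,z^2,\dots)$, for which $d(z,w)=|z-w|/|1-z\bar w|$. Conditions (H1)--(H3) hold with $Q=2$ on the discs of radii $r$ and $r'$, and $\log l=\log n+O(1)$. By \eqref{hyperbolic} and \eqref{jensen}, we may realize
\[
\mathcal L_{\mathcal Z_\infty}-\E\mathcal L_{\mathcal Z_\infty}=\Phi-\chi*\Phi.
\]
Lemma \ref{average} on the larger disc bounds the variances of $\chi*\Phi$ and of its derivatives. Hence $\sup_T|\chi*\Phi|=\OP$ by the Sobolev embedding, and \eqref{goal} follows from Theorem \ref{thm-main}.
\end{proof}

For the Ginibre ensemble we look at a small cap of a much larger spherical ensemble. This is where we need Theorem \ref{thm-main} for random families, with uniform constants.

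\begin{proof}[Proof of Theorem \ref{thm-char}(1)]
Fix a large $n$. For an integer $i\ge1$ let $N=\lceil ne^i\rceil$, and consider the $N$-dimensional subspaces
\[
V_z=\C^N\otimes\big(1,z\sqrt{n/N}\big),\qquad |z|\le r'.
\]
The quantity $e^id(z,w)^2$ is comparable to $|z-w|^2$. We apply Section 2 with $k=N$, so that $m_i=n$. All constants below are independent of $i$ and $n$. By \eqref{bartlett},
\[
\Phi=S_i+\widetilde\Phi,
\]
where $\widetilde\Phi$ is the field defined by $g_n,\dots,g_1$ and the $n$-dimensional subspaces $V_z^{(n)}$.

These subspaces are independent of $g_n,\dots,g_1$. They are almost surely continuous in $z$: they are the kernels of a generic pencil of $(N-n)\times N$ matrices, and the matrices of deficient rank have complex codimension $n+1\ge2$. Their squared distance is $D_i(z,w)$. By \eqref{moments},
\[
\E D_i^{p/2}\le C|z-w|^p,
\]
which is (H2). By \eqref{good} and Lemma \ref{scale}(3),
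\[
\Pp(D_i<c|z-w|^2)\le\Pp(\G_i^c)\le C/n,
\]
which gives (H3) with $Q=2$. As in the previous proof, $\max_T(\widetilde\Phi-\chi*\widetilde\Phi)$ satisfies the expansion \eqref{goal}, uniformly in $i$.

For the first $i$ scales, Lemma \ref{scale}(2) and \eqref{moments} give
\[
\|S_i(z)-S_i(w)\|_p\le C\sum_{j\le i}e^{j/2}d(z,w)\le C|z-w|.
\]
As $p>2$, Kolmogorov's criterion shows that the oscillation of $S_i$ on $\{|z|\le r'\}$ is bounded in $L^p$. Hence so is $\sup_T|S_i-\chi*S_i|$.

Let $\mathcal Z_i$ be the set of zeros of $\det(G_0+z\sqrt{n/N}\,G_1)$, where the matrices have size $N$. By \eqref{jensen},
\[
\mathcal L_{\mathcal Z_i}-\E\mathcal L_{\mathcal Z_i}=\Phi-\chi*\Phi.
\]
We have thus proved \eqref{goal} for $\mathcal Z_i$, with tail bounds that are uniform in $i$.

We now let $i\to\infty$ with $n$ fixed. By \eqref{sphere}, the kernel of $\mathcal Z_i$ with respect to Lebesgue measure converges locally uniformly to
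\[
\frac n\pi\, e^{nz\bar w-n|z|^2/2-n|w|^2/2}.
\]
So $\mathcal Z_i$ converges in law to $\mathcal Z_\infty$, and $\E\mathcal L_{\mathcal Z_i}\to\E\mathcal L_{\mathcal Z_\infty}$ uniformly on $T$. The function $e^\phi$ is continuous and equals one outside a compact set. The maximum in \eqref{goal} is therefore a continuous function of the configuration, and the tail bounds pass to the limit. This proves \eqref{goal}, and Lemma \ref{local} completes the proof.
\end{proof}

\end{document}
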